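\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\vbl}{\operatorname{var}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathcal{D}}

\title[Glauber dynamics for random $k$-SAT]{Polynomial mixing of Glauber dynamics for random $k$-SAT at density $2^k/\operatorname{poly}(k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

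\begin{abstract}
We consider the single-site Glauber dynamics on the solutions of a random $k$-SAT formula with $n$ variables and $\lfloor\alpha n\rfloor$ clauses. For all large $k$ and all $\alpha\le 2^k/k^{40}$, we prove that with high probability over the formula the dynamics satisfies a Poincaré inequality and mixes in $n^{O(k^2)}$ steps from every initial solution. The density is optimal up to the power of $k$. Other sampling algorithms were known in this range, but to our knowledge no polynomial mixing bound for the single-site chain was known at any density exponential in $k$. Variables of high degree form rare regions of logarithmic size, as in the Griffiths phase of a disordered magnet. We remove them by an event-field localization whose correlation matrix is controlled, for all pinnings at once, by a percolation argument. The remaining formula is treated by tracing rejected updates backward in time.
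\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $k$ and a density $\alpha>0$. The random $k$-SAT formula $\Phi$ on the variables $V=\{1,\dots,n\}$ consists of $m=\lfloor\alpha n\rfloor$ independent clauses. Each clause is a disjunction of literals on a uniformly random set of $k$ distinct variables, with independent fair signs. We write $\Omega\subset\{0,1\}^V$ for the set of solutions and $\mu$ for the uniform measure on $\Omega$. The formula is the quenched disorder of the model.

For large $k$, solutions exist up to density $2^k\ln2-O(1)$ \cite{DSS}. Their geometry changes much earlier: above density $(1+o_k(1))2^k\ln k/k$, they shatter into exponentially many well separated pieces \cite{AC}. Below this point, the picture from statistical physics \cite{KMRSZ} is that of a single state in which local dynamics equilibrates quickly.

Sampling from $\mu$ has been studied intensively. Following Moitra's work on bounded degree formulas \cite{Moitra}, polynomial time algorithms were obtained at densities about $2^{k/300}$ \cite{GGGY}, $2^{0.039k}$ \cite{CGG} and $2^{k/3}$ \cite{HWY}. Chen, Lonkar, Wang, Yang and Yin \cite{CLWYY} reached $2^k/\operatorname{poly}(k)$, and He, Li and Yang \cite{HLY} recently gave a faster sampler at densities of this form.

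These results leave open the behavior of the simplest algorithm. The \emph{Glauber dynamics} picks a uniformly random variable and resamples it from $\mu$ given the others. In other words, it proposes a fair bit and accepts it unless a clause would become violated. The Markov chain algorithms of \cite{FGYZ,CGG} avoid this chain and work with a projection of $\mu$ onto a set of marked variables. As explained in \cite{CGG}, the usual spatial mixing conditions fail on $\Omega$, and even connectivity of the state space is a problem. Connectivity under single flips is the subject of the recent paper of Wang, Yin, Yu and Zhang \cite{WYYZ}, but the existence of paths does not bound a mixing time. The closest mixing result that we know is due to Hermon, Sly and Zhang \cite{HSZ}. They prove rapid mixing at density $O(2^k/k^2)$ for random regular \emph{monotone} formulas. In that model degrees are bounded, and a proposal that makes a literal true is never rejected. Both features are absent from random $k$-SAT.

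In this paper we prove that Glauber dynamics for random $k$-SAT mixes in polynomial time at density $2^k/\operatorname{poly}(k)$. Let $\Var_xf$ be the conditional variance of $f:\Omega\to\mathbb R$ given all variables except $x$. The Dirichlet form and the spectral gap of the chain are given by
\begin{equation}
\DD(f):=\sum_{x\in V}\mu(\Var_xf),\qquad \mathbf{gap}:=\inf_{f}\frac{\DD(f)}{n\Var_\mu f},
\end{equation}
where the infimum is over nonconstant $f$.

\subsection{Polynomial time mixing from every solution}

\begin{theorem}\label{thm:main}
There are absolute constants $k_0$ and $C$ such that the following holds for every fixed $k\ge k_0$ and $0<\alpha\le2^k/k^{40}$. With probability $1-o(1)$ over $\Phi$ as $n\to\infty$, the set $\Omega$ is nonempty and
$$
\Var_\mu f\le n^{Ck^2}\DD(f)\qquad\text{for all }f:\Omega\to\mathbb R.
$$
Consequently, the $\epsilon$-mixing time of Glauber dynamics from the worst initial solution is at most $n^{Ck^2+1}(n+\ln(1/\epsilon))$.
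\end{theorem}

\begin{remark}
In the shattered phase of \cite{AC} the chain is not irreducible, so only the power of $k$ in the density can be improved. We have not optimized this power or the constant $k_0$, and our method does not reach the order $2^k/k$.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} implies that $\Omega$ is connected under single flips. We claim no novelty for connectivity; see \cite{WYYZ}. Nor does the theorem improve the running time of the best known samplers. Its content is the bound for the single-site chain, valid for every starting point.
\end{remark}

\subsection{Overview of the proof}

There are two obstacles. The formula has variables of unbounded degree, and the initial solution may block every move in a large neighborhood of a given variable.

\subsubsection{Localization on the rare regions}
For the first obstacle we follow Han's treatment of the random field Ising model \cite{Han}. That paper uses the edge-field localization of Chen, Ju, Miao, Yin and Zhang \cite{CJMYZ}, a localization scheme in the sense of \cite{CE} which reveals events and tilts against the unrevealed ones. Han's observation is that a single quenched percolation estimate bounds the correlation matrix by $O(\log n)$, for every pinning and at every time. Since the path has bounded length, only a polynomial factor is lost in the variance.

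Our rare regions are clusters grown around the variables of high degree, as in \cite{CF,GGGY}. A hard clause cannot be weakened by tilting, so the path cannot end at a product measure. We instead fix a reference assignment on each cluster and tilt against all other assignments, at a rate proportional to the total degree of the cluster. At the end of the path each cluster is either pinned or so strongly biased that Dobrushin's condition holds. The percolation estimate uses a two-copy exchange as in \cite{vdB}. Its exploration rule is a symmetric form of the constraint-wise coupling of \cite{WY,CLWYY}.

\subsubsection{The formula with the rare regions pinned}
We do not localize the other variables, because pinning many of them leaves short clauses of large degree. Instead we couple two copies of the systematic scan and trace rejected updates backward in time, in the spirit of \cite{HSZ}. Without monotonicity, one rejection can be caused by many earlier ones, so this history may reach linear size. We count histories in two ways. Averaging over the \emph{signs of the formula} on time intervals of bounded length shows that a history has at most $2^{-k/5}n$ rejections per sweep. At that size the formula expands almost perfectly, and averaging over the \emph{proposals} shows that no history lasts for $100\log_2 n$ sweeps.

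\subsection{Facts, notations and conventions}

Throughout, $k$ is larger than an absolute constant, $n$ is large in terms of $k$, and
$$
D:=2^k/k^{37}\ge k^3\alpha,\qquad L:=\lceil\log_2n\rceil .
$$
For a set $T$ of clauses, $\vbl(T)$ is the set of their variables. We call $T$ \emph{connected} if it is connected in the graph joining two clauses that share a variable. The degree $\deg(x)$ is the number of clauses containing $x$, and $\deg(U):=\sum_{x\in U}\deg(x)$. The number of \emph{repeats} in a list of sets is the sum of their sizes minus the size of their union.

We use two counting bounds. First, $\sum_{i\le j}\binom Ni\le(eN/j)^j$ for $0<j\le N$. Second, a graph of maximal degree $\Delta$ has at most $(e\Delta)^{j-1}$ connected sets of size $j$ containing a given vertex \cite{BCKL}.

\begin{fact}[\cite{LP}, Chapter 12]\label{fact:mix}
A reversible chain with nonnegative spectrum and uniform stationary law on $\Omega$ has $\epsilon$-mixing time at most $\lceil\mathbf{gap}^{-1}\ln(|\Omega|/\epsilon)\rceil$.
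\end{fact}

\begin{fact}[Local lemma \cite{EL,HSS}]\label{fact:lll}
Consider a family of events, each of probability at most $p$ and each determined by at most $k$ of some independent variables. Suppose that each variable is used by at most $D$ events and that $4pkD\le1$. Let $\mathcal N$ be the event that no member of a given subfamily occurs. Then $\PP(\mathcal N)>0$, and every event in the family has probability at most $2p$ given $\mathcal N$. Moreover, any event $E$ determined by $j$ variables satisfies $\PP(E\mid\mathcal N)\le(1-2p)^{-jD}\PP(E)$.
\end{fact}

\section{Bad clusters and their localization scheme}

\subsection{Quenched properties of the formula}

Let $\sigma,\sigma'$ be two assignments. Their \emph{hybrid at $x$} uses $\sigma'$ on the variables $y<x$ and $\sigma$ on the variables $y\ge x$. A clause is \emph{$(\sigma,\sigma')$-critical} if it has a variable $x$ whose literal is its only true literal under the hybrid at $x$. Set $\gamma:=2^{-500}$.

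\begin{lemma}\label{lem:formula}
With probability $1-o(1)$, the formula has the following properties.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item Every set $T$ of at most $2^{-k/5}n$ clauses has $|\vbl(T)|\ge(k-7)|T|$.
\item For every $j\ge1$ there are at most $n^2D^j$ connected sets of $j$ clauses.
\item Every $U\subset V$ has $\deg(U)\le D|U|/2+2n$. If $U\subset\vbl(T)$ for a connected set $T$, then also $\deg(U)\le D|U|/2+10k|T|+3L$.
\item If $F\subset V$ and $|F|\le\gamma n$, then at most $|F|/100+2^{-k}n$ clauses have at least $k/100$ variables in $F$.
\item For every pair $\sigma,\sigma'$, at most $n/\log_2k$ clauses are $(\sigma,\sigma')$-critical.
\end{enumerate}
\end{lemma}

These are first moment estimates, and we prove them in Section \ref{sec:formula}. Until then we assume (R1)--(R5). Property (R1) says that $T$ has at most $7|T|$ repeats. A variable lying in $j\ge2$ clauses of $T$ causes $j-1\ge j/2$ repeats, so for such $T$,
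\begin{equation}\label{eq:private}
\text{at most $14|T|$ literals of $T$ are on variables lying in two or more clauses of $T$.}
\end{equation}

\subsection{Bad clusters}

Call a variable \emph{heavy} if its degree exceeds $D$. Start with $B$ equal to the set of heavy variables. As long as some clause not yet declared bad has at least $15$ variables in $B$, declare it \emph{bad} and add its variables to $B$. The variables in the final set $B$ are bad. All other variables and clauses are \emph{good}. Thus a good variable has degree at most $D$ and lies only in good clauses, and a good clause has at most $14$ bad variables.

The \emph{clusters} are the connected components of the hypergraph on $B$ formed by the bad clauses. For a cluster $K$, let $d_K:=\deg(K)$ and let $\Omega_K\subset\{0,1\}^K$ be the set of assignments satisfying its bad clauses. A set of clauses is \emph{saturated} if it contains all bad clauses of every cluster that it meets.

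\begin{lemma}\label{lem:clusters}
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $|B|\le2^{-k/2}n$.
\item A connected saturated set $T$ with $\ell$ good clauses has at most $(\ell+L)/(2k)$ bad clauses, and $\deg(B\cap\vbl(T))\le3k^2(\ell+L)$.
\item Every cluster satisfies $|K|\le d_K$ and $D<d_K\le6k^2L$.
\item Every $\Omega_K$ is nonempty and connected under single flips.
\end{enumerate}
\end{lemma}

\begin{proof}
By (R3) there are at most $4n/D$ heavy variables. Consider a union of clusters with $h$ heavy variables and $b$ bad clauses. The first $j$ of these clauses to be declared bad contain at most $h+(k-15)j$ variables. If $b>h/8$, this contradicts (R1) for $j=\lfloor h/8\rfloor+1$. Hence $b\le h/8$, and the union has at most $h+kb\le kh/4$ variables. This gives (a), and it shows that (R1) applies to every set of bad clauses.

For (b), the set $U=B\cap\vbl(T)$ is a union of clusters. Applying (R3) to its heavy variables gives $h\le(20k|T|+6L)/D$. Therefore $b\le(\ell+b+L)/(4k)$, which implies the bound on $b$. Applying (R3) to $U$ gives
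$$
\deg(U)\le(k/4+1)(10k|T|+3L)\le3k^2(\ell+L).
$$

Every cluster contains a heavy variable, and every bad variable has positive degree. This gives the lower bounds in (c). For the upper bound, apply (b) to the bad clauses of $K$. If there are none, then $K$ is a single variable, and we apply (b) to the saturation of one clause containing it.

For (d), we show by induction that every set $T$ of bad clauses has a nonempty and connected set of solutions. By \eqref{eq:private}, some $c\in T$ has a variable $y$ that lies in no other clause of $T$. Any solution of $T\setminus\{c\}$ becomes a solution of $T$ once the literal of $y$ is made true. To join two solutions of $T$, make this literal true, follow a path for $T\setminus\{c\}$ that does not move $y$, and give $y$ its final value.
\end{proof}

For a good clause $c$, let $c^\circ$ be the disjunction of its literals on good variables. Put $\Omega_B:=\prod_K\Omega_K$. For $\eta\in\Omega_B$, let $Z(\eta)$ be the number of solutions extending $\eta$, and let $\mu^\eta$ be their uniform law. Let $A_K$ be the event that $c^\circ$ is true for every good clause $c$ meeting $K$.

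\begin{lemma}\label{lem:uniform}
For every $\eta\in\Omega_B$ we have $Z(\eta)>0$, and the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Under $\mu^\eta$, any $j$ literals on distinct good variables are all false with probability at most $2^{-j}(1+1/k)^j$.
\item We have $\mu^\eta(A_K)\ge2^{-d_K}$. Neither $Z(\eta)\mu^\eta(A_K)$ nor the law of the good variables under $\mu^\eta(\cdot\mid A_K)$ depends on $\eta_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under $\mu^\eta$ the good variables are fair bits, conditioned to satisfy $c^\circ$ for each good clause $c$ that $\eta$ does not satisfy. Apply Fact \ref{fact:lll} to the events ``$c^\circ$ is false'' with $p=2^{14-k}$. This gives $Z(\eta)>0$ and (a). Imposing the at most $d_K$ conditions of $A_K$ one at a time gives $\mu^\eta(A_K)\ge(1-2p)^{d_K}\ge2^{-d_K}$. Once they are imposed, the list of constraints no longer depends on $\eta_K$.
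\end{proof}

\subsection{Cluster-field denoising}

A \emph{weighted measure} is a probability measure of the form
$$
\nu(\sigma)\propto\mu(\sigma)\prod_Kw_K(\sigma_K),
$$
where each $w_K:\Omega_K\to[0,\infty)$ is not identically zero. This class is closed under pinning clusters. Given $\sigma_B=\eta$, every weighted measure reduces to $\mu^\eta$.

Fix a reference assignment $o_K\in\Omega_K$ for each cluster, and set $r_K:=20d_K$. The next definition is the event-field denoising of \cite{CJMYZ} for the events $\{\sigma_K=a\}$, $a\ne o_K$, with rates depending on $K$.

\begin{definition}
Sample $X\sim\mu$ and independent exponential times $\tau_K$ of rates $r_K$. If $X_K\ne o_K$, reveal $X_K$ at time $\tau_K$. Let $\mathcal F_t$ be the information revealed by time $t$, and let $\nu_t:=\operatorname{Law}(X\mid\mathcal F_t)$.
\end{definition}

By Bayes' rule, $\nu_t$ is a weighted measure. Revealed clusters are pinned, and an unrevealed cluster has weights $w_K(o_K)=1$ and $w_K(a)=e^{-tr_K}$ for $a\ne o_K$.

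For a weighted measure $\nu$, define a matrix indexed by the pairs $(K,a)$ with $a\ne o_K$ and $\nu(\sigma_K=a)>0$:
$$
\Cor_\nu\big((K,a),(K',b)\big):=r_{K'}\big[\nu(\sigma_{K'}=b\mid\sigma_K=a)-\nu(\sigma_{K'}=b)\big].
$$
The following is the usual passage from spectral stability to conservation of variance \cite{CE,CJMYZ}. We include the proof because our rates are not uniform.

\begin{lemma}\label{lem:conserve}
The eigenvalues of $\Cor_\nu$ are real. If they are at most $\Lambda\ge0$ for every weighted measure $\nu$, then $\Var_\mu f\le e^\Lambda\,\E[\Var_{\nu_1}f]$ for every $f$.
\end{lemma}

\begin{proof}
For $i=(K,a)$ write $E_i=\{\sigma_K=a\}$, $r_i=r_K$ and
$$
u_i=\sqrt{r_i/\nu(E_i)}\,\big(\mathbf 1_{E_i}-\nu(E_i)\big).
$$
Conjugating the Gram matrix of the $u_i$ in $L^2(\nu)$ by $\operatorname{diag}(\sqrt{r_i\nu(E_i)})$ gives $\Cor_\nu$. So the eigenvalues are real, and
$$
\sum_ir_i\nu(E_i)\big(\nu(f\mid E_i)-\nu(f)\big)^2=\sum_i\nu(u_if)^2\le\Lambda\Var_\nu f .
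$$
The martingale $\nu_t(f)$ jumps to $\nu_t(f\mid E_i)$ at rate $r_i\nu_t(E_i)$, and it has finite variation. Hence the left side above, at $\nu=\nu_t$, is the rate of its predictable quadratic variation. Since $\E[\nu_t(f^2)]$ is constant, we get $\frac{d}{dt}\E[\Var_{\nu_t}f]\ge-\Lambda\E[\Var_{\nu_t}f]$. Integrate over $[0,1]$.
\end{proof}

\section{The largest eigenvalue of the correlation matrix}

\subsection{An exploration of two solutions}

We need two versions of one exploration.
\begin{itemize}
\item In the \emph{full} version, a set of variables is admissible if it contains every cluster that it meets. For a good clause $c$, let $\hat c$ be the smallest admissible set containing its variables.
\item In the \emph{pinned} version, the admissible sets are the sets of good variables, and $\hat c$ is the set of variables of $c^\circ$.
\end{itemize}
Let $X,Y$ be two solutions. A good clause $c$ \emph{fails} for an admissible set $R$ if it meets $R$, if $\hat c\not\subset R$, and if in at least one of $X,Y$ no literal of $c^\circ$ outside $R$ is true. Start from an admissible seed. While some clause fails, take the first one in a fixed order and add $\hat c$ to the current set. Denote the final set by $R=R(X,Y)$.

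\begin{lemma}\label{lem:swap}
Every good clause that meets $R$ and has $\hat c\not\subset R$ is satisfied, in both $X$ and $Y$, by a good variable outside $R$. The set $R$ does not change if we exchange the values of $X$ and $Y$ outside $R$, or if we exchange them on $R$.
\end{lemma}

\begin{proof}
The first claim says that no clause fails for $R$. Let $R^*$ be any admissible superset of the seed for which no clause fails. If $c$ fails for a subset of $R^*$, then $\hat c\subset R^*$, since otherwise $c$ would fail for $R^*$. So $R$ is the smallest such set $R^*$.

Now exchange the values outside $R$. Still no clause fails for $R$. Let $R'\subset R$ be admissible and let $c$ meet $R'$. If $\hat c\subset R$, then whether $c$ fails for $R'$ depends only on the values on $R$. If not, $c$ fails for $R'$ neither before nor after the exchange. So the smallest set is again $R$. An exchange on $R$ is an exchange outside $R$ followed by renaming $X$ and $Y$.
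\end{proof}

For a cluster $K$ we use the following seeds. In the full version the seed is $K$, and we put $T_0=\varnothing$. In the pinned version, $T_0$ is the set of good clauses meeting $K$, and the seed is $\bigcup_{c\in T_0}\hat c$. Put $\zeta:=2^{31-k}$, so that $k^3D\zeta\le2^{-10}$.

\begin{lemma}\label{lem:witness}
Let $X,Y$ be independent, each distributed according to a weighted measure. Let $T$ be a set of $\ell\le L$ good clauses. In either version, the probability that the first $\ell$ clauses taken by the exploration form $T$ is at most $2^{14|T_0|}\zeta^\ell$.
\end{lemma}

\begin{proof}
Clauses of $T_0$ never fail, so we may assume $T\cap T_0=\varnothing$. Call a good variable of a clause of $T$ private if it lies in no other clause of $T\cup T_0$. By \eqref{eq:private}, and since each good clause has at most $14$ bad variables, there are at least $(k-28)\ell-14|T_0|$ private variables.

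When $c\in T$ is taken, its private variables are outside the current set. So their literals are all false in $X$ or all false in $Y$. There are $2^\ell$ ways to assign the clauses to $X$ or $Y$. By independence and Lemma \ref{lem:uniform}(a), each has probability at most $e^\ell2^{-(k-28)\ell+14|T_0|}$.
\end{proof}

\subsection{The eigenvalue bound}

\begin{proposition}\label{prop:eigen}
Every weighted measure $\nu$ satisfies $\lambda_{\max}(\Cor_\nu)\le280k^2L$.
\end{proposition}

\begin{proof}
Fix a row $(K,a)$. Take independent $X\sim\nu(\cdot\mid\sigma_K=a)$ and $Y\sim\nu$, and run the full exploration from $K$. By Lemma \ref{lem:swap}, exchanging $X$ and $Y$ outside $R$ is an involution on pairs of solutions. It preserves $X_K$ and the product of all the weights, hence the law of $(X,Y)$. Thus for every cluster $K'$ and every $b$,
$$
\PP(X_{K'}=b,\ K'\not\subset R)=\PP(Y_{K'}=b,\ K'\not\subset R).
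$$
It follows that the absolute row sum is at most
\begin{equation}\label{eq:row}
\sum_{K'}2r_{K'}\PP(K'\subset R)=40\,\E[\deg(R\cap B)].
\end{equation}

The saturation of any nonempty initial segment of the clauses taken is connected. If fewer than $L$ clauses are taken, Lemma \ref{lem:clusters}(b) and (c) therefore give $\deg(R\cap B)\le6k^2L$.

Otherwise, let $T$ consist of the first $L$ clauses. Its saturation is connected, determines $T$, and has between $L$ and $L+L/k$ clauses. By (R2) and $D^{1/k}\le2$, there are at most $(L+1)n^2(2D)^L$ possibilities for $T$. By Lemma \ref{lem:witness}, this case has probability at most
$$
(L+1)n^2(2D\zeta)^L\le n^{-7}.
$$
Since always $\deg(R\cap B)\le km$, we get $\E[\deg(R\cap B)]\le7k^2L$. The largest eigenvalue is at most the largest absolute row sum, so \eqref{eq:row} finishes the proof.
\end{proof}

\section{The end of the flow and the Poincaré inequality}

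\subsection{Approximate tensorization over clusters}

For distinct clusters $K,K'$, let $\iota_{KK'}$ be the maximum of $|\mu^\eta(A_K)-\mu^{\eta'}(A_K)|$ over $\eta,\eta'\in\Omega_B$ that agree outside $K'$.

\begin{lemma}\label{lem:influence}
For every cluster $K$ we have $\sum_{K'\ne K}\iota_{KK'}\le2^{17d_K}$.
\end{lemma}

\begin{proof}
Write $d=d_K$. Take independent $X\sim\mu^\eta$ and $Y\sim\mu^{\eta'}$, and run the pinned exploration with the seed associated to $K$. Say that a set of good variables \emph{reaches} $K'$ if some clause meets both this set and $K'$.

If $R$ does not reach $K'$, then $\eta$ and $\eta'$ impose the same constraints through the clauses meeting $R$. By Lemma \ref{lem:swap}, exchanging $X$ and $Y$ on $R$ is then a measure preserving involution of this event. The event $A_K$ is determined by the seed, so
\begin{equation}\label{eq:reach}
|\mu^\eta(A_K)-\mu^{\eta'}(A_K)|\le\PP(R\text{ reaches }K').
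\end{equation}

Let $\mathcal T_\ell$ be the family of sets of $\ell$ good clauses in which every component contains a seed variable. Here two clauses are adjacent if they share a good variable. The first $\ell$ clauses taken always form a member of $\mathcal T_\ell$. The seed has at most $kd$ variables, and different components contain different ones. With $y=1/(k^3D)$ this gives
$$
\sum_{\ell\ge0}|\mathcal T_\ell|y^\ell\le\Big(1+\sum_{j\ge1}D(ekD)^{j-1}y^j\Big)^{kd}\le e^d .
$$
Hence $|\mathcal T_\ell|\,2^{14d}\zeta^\ell\le2^{16d-10\ell}$.

We now bound \eqref{eq:reach} by Lemma \ref{lem:witness}, which is uniform in $\eta,\eta'$. Either the exploration stops after $\ell<L$ clauses or it takes at least $L$. For $T\in\mathcal T_\ell$, the good variables of $T\cup T_0$ reach at most $14kD(\ell+d)$ clusters. There are at most $n$ clusters in all. Therefore
$$
\sum_{K'\ne K}\iota_{KK'}\le2^{16d}\Big(\sum_{\ell<L}14kD(\ell+d)2^{-10\ell}+n2^{-10L}\Big)\le2^{17d},
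$$
where the last step uses $d>D$.
\end{proof}

\begin{proposition}\label{prop:terminal}
For every realization $\nu$ of $\nu_1$ and every function $g$ of $\sigma_B$,
$$
\Var_\nu g\le2\sum_K\nu\big(\Var_\nu(g\mid\sigma_{B\setminus K})\big).
$$
\end{proposition}

\begin{proof}
Only the unrevealed clusters matter. Let there be $q$ of them. Their joint law has full support on a product space. Fix one of them, $K$, with $d=d_K$, and condition on $\sigma_{B\setminus K}=\eta$. By Lemma \ref{lem:uniform}(b), the odds of $a\ne o_K$ against $o_K$ are
$$
e^{-20d}\,\frac{Z(a,\eta)}{Z(o_K,\eta)}=e^{-20d}\,\frac{\mu^{(o_K,\eta)}(A_K)}{\mu^{(a,\eta)}(A_K)} .
$$
Both probabilities lie in $[2^{-d},1]$. So changing $\eta$ on $K'$ changes these odds by at most $2\cdot4^de^{-20d}\iota_{KK'}$. Summing over $a$, it changes the conditional law of $\sigma_K$ in total variation by at most $a_{KK'}:=2\cdot8^de^{-20d}\iota_{KK'}$. Lemma \ref{lem:influence} gives $\sum_{K'\ne K}a_{KK'}\le1/2$, which is Dobrushin's condition.

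The conclusion is now standard \cite{Wu}. Let $P_K$ be conditional expectation given $\sigma_{B\setminus K}$. Let $\delta_K(g)$ be the largest change of $g$ under a change of $\sigma_K$, and put $\delta=\sum_K\delta_K$. Then $\delta_K(P_Kg)=0$ and $\delta_{K'}(P_Kg)\le\delta_{K'}(g)+a_{KK'}\delta_K(g)$. Hence $\delta(\sum_KP_Kg)\le(q-\frac12)\delta(g)$. So every nonconstant eigenfunction of the self-adjoint operator $\sum_K(I-P_K)$ has eigenvalue at least $1/2$.
\end{proof}

\subsection{From clusters to single variables}

The remaining input concerns the formula with all clusters pinned. Set $t_*:=100L$ and $C_*:=4nt_*^2$.

\begin{theorem}\label{thm:pinned}
With probability $1-o(1)$ over $\Phi$, for every $\eta\in\Omega_B$ and every $f$,
$$
\Var_{\mu^\eta}f\le C_*\sum_{x\notin B}\mu^\eta(\Var_xf).
$$
\end{theorem}

We prove Theorem \ref{thm:pinned} in Section \ref{sec:scan}. A decomposition argument in the style of \cite{JSTV} lets us unpin one cluster.

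\begin{lemma}\label{lem:one}
On the event of Theorem \ref{thm:pinned}, every cluster $K$ satisfies
$$
\mu\big(\Var_\mu(f\mid\sigma_{B\setminus K})\big)\le6\cdot8^{d_K}C_*\,\DD(f).
$$
\end{lemma}

\begin{proof}
Write $d=d_K$ and $o=o_K$, and let $\rho$ be $\mu$ conditioned on a value of $\sigma_{B\setminus K}$. For $a\in\Omega_K$, let $f_a$ be $f$ at $\sigma_K=a$, as a function of the good variables, and let $\rho^a$ be their conditional law. By Lemma \ref{lem:uniform}(b), neither $\omega:=\rho^a(\cdot\mid A_K)$ nor $\kappa:=\rho(\sigma_K=a,\,A_K)$ depends on $a$. Also $\kappa=\rho(A_K)/|\Omega_K|\ge4^{-d}$. We have
$$
\Var_\rho f\le3\sum_a\rho(\sigma_K=a)\Big[\Var_{\rho^a}f_a+\big(\rho^a(f_a)-\omega(f_a)\big)^2+\big(\omega(f_a)-\omega(f_o)\big)^2\Big].
$$
Since $\omega\le2^d\rho^a$, the second term is at most $2^d\Var_{\rho^a}f_a$. By Theorem \ref{thm:pinned}, the first two terms together contribute at most $6\cdot2^dC_*\sum_{x\notin B}\rho(\Var_xf)$.

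For the third term, Lemma \ref{lem:clusters}(d) gives a simple path from $a$ to $o$ in $\Omega_K$, of length less than $2^d$. Summing over all pairs $\{b,b'\}\subset\Omega_K$ that differ in one variable,
$$
\big(\omega(f_a)-\omega(f_o)\big)^2\le2^d\sum_{\{b,b'\}}\omega\big((f_b-f_{b'})^2\big)\le\frac{2^{d+1}}{\kappa}\sum_{x\in K}\rho(\Var_xf).
$$
Add the two bounds and average over $\sigma_{B\setminus K}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume the events of Lemma \ref{lem:formula} and Theorem \ref{thm:pinned}. Then $\Omega\ne\varnothing$ by Lemma \ref{lem:uniform}. Applying Proposition \ref{prop:terminal} to $g=\nu_1(f\mid\sigma_B)$ gives
$$
\Var_{\nu_1}f\le\nu_1\big(\Var_{\nu_1}(f\mid\sigma_B)\big)+2\sum_K\nu_1\big(\Var_{\nu_1}(f\mid\sigma_{B\setminus K})\big).
$$
Take the expectation over the localization. Additional conditioning on $\mathcal F_1$ can only lower an expected conditional variance, so we may replace $\nu_1$ by $\mu$ on the right. Lemma \ref{lem:conserve}, Proposition \ref{prop:eigen}, Theorem \ref{thm:pinned} and Lemma \ref{lem:one} now give
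$$
\Var_\mu f\le e^{280k^2L}\big(1+12n\,8^{6k^2L}\big)C_*\,\DD(f)\le n^{Ck^2}\DD(f).
$$
The transition matrix is an average of orthogonal projections, so its spectrum is nonnegative. The mixing bound follows from Fact \ref{fact:mix}.
\end{proof}

\section{Relaxation with the clusters pinned}\label{sec:scan}

This section proves Theorem \ref{thm:pinned}. We set $s:=40k^2$ and $\theta:=2^{-k/4}$.

\subsection{The systematic scan and the history of a disagreement}

A \emph{site} is a pair $(x,t)\in V\times\{1,\dots,t_*\}$, and it is good if $x$ is good. Attach independent fair bits $\xi(x,t)$ to the sites. Fix $\eta\in\Omega_B$. In sweep $t$, the scan visits the good variables in increasing order and sets $x$ to $\xi(x,t)$ if the result is a solution. Otherwise we call the site \emph{blocked}, and $x$ keeps the value $1-\xi(x,t)$. Each step is a heat-bath update for $\mu^\eta$.

A blocked site $(x,t)$ is blocked by some good clause whose only true literal is that of $x$. This literal stays true for the rest of the sweep, so a clause blocks at most one site per sweep. By (R5), at most $n/\log_2k$ sites are blocked in each sweep.

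For a clause $c$ containing $x$ and a site $z=(x,t)$ with $t\ge2$, define the \emph{window}
$$
w(c,z):=\{(y,t):y\in\vbl(c),\ y\le x\}\cup\{(y,t-1):y\in\vbl(c),\ y>x\}.
$$
It lists the most recent visits to the variables of $c$. If $c$ blocks $z$, then the proposal falsifies the literal of $c$ at every good site of the window that is not blocked.

Run two scans $X,Y$ with the same $\eta$ and the same proposals, from arbitrary initial solutions. From now on, ``blocked'' means blocked in at least one of them. For each blocked site $z$, choose a scan in which it is blocked and a clause $c(z)$ that blocks it there. If $z=(x,t)$ with $t\ge2$, its \emph{children} are the blocked sites among $(x,t-1)$ and $w(c(z),z)\setminus\{z\}$. There are at most $k$ children, and their variables lie in $c(z)$.

If the scans disagree after the update at a site, then that site is blocked in exactly one of them. Suppose that they disagree at some site of sweep $t_*$. The \emph{history} $G$ consists of this root site and all its descendants, and we call its elements nodes. Let $g_t$ be the number of nodes in sweep $t$, put $g_{t_*+1}:=1$, and set
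$$
S(t_0,t_1):=\sum_{t_0<t\le t_1}g_t .
$$

\begin{lemma}\label{lem:alive}
For all $1\le t\le t_*$ we have $1\le g_t\le2n/\log_2k$.
\end{lemma}

\begin{proof}
The upper bound was noted above. Let the scans disagree at a node $z=(x,t)$ with $t\ge2$, blocked in $X$ say. Either they already disagreed at $(x,t-1)$, or $Y$ flipped $x$. In the second case $c(z)$ has a true literal in $Y$ that is false in $X$. Either way they disagree at a child of $z$. That child was visited earlier, in sweep $t$ or $t-1$. Iterating, we meet every sweep.
\end{proof}

Given an interval $(t_0,t_1]$ with $t_0\ge1$, choose a maximal set $W$ of nodes in these sweeps such that any two with the same clause are at least two sweeps apart. We call $W$ a \emph{skeleton}. Each clause is used by at most two nodes per sweep, so
\begin{equation}\label{eq:skeleton}
|W|\ge S(t_0,t_1)/6 .
\end{equation}

\subsection{Large histories: averaging over the signs}

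Call an interval $(t_0,t_1]$ \emph{short} if $1\le t_0<t_1\le t_*$ and $t_1-t_0\le s$. The next definition involves only $\Phi$ and $\xi$.

\begin{definition}\label{def:forest}
An \emph{$N$-forest} consists of the following data:
\begin{enumerate}[label=\textup{(\roman*)}]
\item a set $T$ of $N$ clauses, and a set of at most $N/k$ variables that meets every connected component of $T$;
\item a short interval and, for each $c\in T$, a label $j_c\in\{1,2\}$ and a site $z_c$ in this interval whose variable lies in $c$;
\item two arrays of bits $\xi^1,\xi^2$ on $\bigcup_cw(c,z_c)$, both equal to $\xi$ outside a common set of at most $24N$ sites.
\end{enumerate}
We require that, when $c$ is evaluated by $\xi^{j_c}$ on $w(c,z_c)$, its only true literal is the one at $z_c$.
\end{definition}

Call a window of a good clause \emph{dangerous} if the proposals falsify the literals of the clause on at least $0.98k$ of its good sites. A good clause $c$ is \emph{recurrent} in a short interval if it has dangerous windows $w(c,z)$ and $w(c,z')$, where $z,z'$ lie in the interval and are at least two sweeps apart.

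Let $\mathcal A$ be the event that there is no $N$-forest with $N\ge\theta n/8$, and that each short interval has at most $2^{-k/2}n$ recurrent clauses.

\begin{lemma}\label{lem:annealed}
With probability $1-o(1)$ over $\Phi$, we have $\PP_\xi(\mathcal A)\ge1-o(1)$.
\end{lemma}

\begin{proof}
We first fix $\xi$ and count forests in expectation over the unconditioned law of $\Phi$. For $N\ge\theta n/8$, the set of variables in (i) can be chosen in at most $(8ek/\theta)^{N/k}\le2^N$ ways. By Cayley's formula, the expected number of connected sets of $j$ clauses containing a given variable is at most
$$
\binom mj j^{j-1}\frac kn\Big(\frac{k^2}{n}\Big)^{j-1}\le D^j .
$$
Assign each component of $T$ to a chosen variable that it contains. There are at most $4^N$ ways to distribute the sizes, and distinct clauses are independent. So the expected number of choices in (i) is at most $(8D)^N$.

Given the variable sets of the clauses, there are at most $st_*(2ks)^N$ choices in (ii), and at most $(ek/24)^{24N}4^{24N}\le k^{24N}$ choices in (iii). These data prescribe all $kN$ signs, which has probability $2^{-kN}$. The expected number of $N$-forests is thus at most
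$$
st_*\big(16\,s\,k^{25}D2^{-k}\big)^N\le st_*2^{-N}.
$$
Sum over $N\ge\theta n/8$ and apply Fubini's theorem and Markov's inequality. With probability $1-o(1)$ over $\Phi$, such a forest exists with $\PP_\xi$-probability $o(1)$.

Now fix $\Phi$. A given window is dangerous with probability at most $\binom k{\lceil0.98k\rceil}2^{-0.98k}\le2^{-0.83k}$. Windows at least two sweeps apart are disjoint. So the expected number of recurrent clauses in a short interval is at most $m(ks)^22^{-1.66k}\le2^{-0.6k}n$. Clauses sharing no good variable are recurrent independently, so the variance is at most $mkD$. Chebyshev's inequality and a union bound over the at most $st_*$ short intervals finish the proof.
\end{proof}

\begin{proposition}\label{prop:interval}
On $\mathcal A$, every history and every short interval satisfy
$$
S(t_0,t_1)\le\max\{g_{t_0},\ 20k^2g_{t_1+1},\ \theta n\}.
$$
\end{proposition}

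\begin{proof}
Suppose that $\ell:=S(t_0,t_1)$ exceeds all three quantities. Let $T$ be the set of clauses used by the nodes in the interval, and put $N=|T|$. We will show that $N\ge\ell/8$ and that $T$ carries an $N$-forest.

Take a skeleton $W$. Call a node \emph{crowded} if its window has at least $k/100$ blocked sites. These sites are themselves nodes. Apply (R4) to the variables of the nodes in sweeps $t-1$ and $t$; there are at most $\gamma n$ of them by Lemma \ref{lem:alive}. It follows that $W$ has at most $(g_{t-1}+g_t)/100+2^{-k}n$ crowded nodes in sweep $t$. Since $g_{t_0}<\ell$, it has at most $0.03\ell+s2^{-k}n$ in total.

A node that is not crowded has a dangerous window, because $k-14-k/100\ge0.98k$. At most $s2^{-k/2}n$ nodes of $W$ use a recurrent clause. The nodes of $W$ that are not crowded and do not use a recurrent clause have distinct clauses. By \eqref{eq:skeleton} and $\ell>\theta n$,
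$$
N\ge\ell/6-0.03\ell-2s2^{-k/2}n\ge\ell/8 .
$$

Every node in the interval is reached, within the interval, from an entry node. Here an entry node is the root if $t_1=t_*$, and otherwise a child in sweep $t_1$ of a node in sweep $t_1+1$. The clauses of a parent and a child share the variable of the child. So the variables of the entry nodes meet every component of $T$, and their number is at most $kg_{t_1+1}\le N/k$.

For each $c\in T$, let $z_c$ be a node in the interval that uses $c$, and let $j_c$ indicate the scan chosen for that node. Let $\xi^1,\xi^2$ be the values of $X,Y$ after the visit to each site, with the pinned values at bad sites. They agree with $\xi$ except at blocked or bad sites. The number of such sites in the windows is at most
$$
\ell+g_{t_0}+(s+1)|B|\le3\ell\le24N .
$$
We have found an $N$-forest with $N\ge\theta n/8$, contradicting $\mathcal A$.
\end{proof}

\begin{corollary}\label{cor:thin}
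On $\mathcal A$, every history has $g_t\le M:=20k^2\theta n$ for all $t>s$.
\end{corollary}

\begin{proof}
Call $t$ thin if $g_t\le\theta n$. In particular, $t_*+1$ is thin. Let $t_1>s$ and suppose that $t_1+1$ is thin. Proposition \ref{prop:interval} gives $S(t_0,t_1)\le\max\{g_{t_0},M\}$ for $t_1-s\le t_0<t_1$.

If $S(t_1-s/2,t_1)>M$, then for each $t_0\in(t_1-s,t_1-s/2]$ we must have $g_{t_0}\ge S(t_0,t_1)$, that is, $S(t_0-1,t_1)\ge2S(t_0,t_1)$. This gives $S(t_1-s,t_1)>2^{s/2}M>sn$, which is impossible.

So $S(t_1-s/2,t_1)\le M$. All sweeps in $(t_1-s/2,t_1]$ then have $g_t\le M$, and one of them has $g_t\le2M/s=\theta n$. Repeat the argument from this earlier thin sweep.
\end{proof}

\subsection{Small histories: averaging over the proposals}

\begin{proposition}\label{prop:couple}
With probability $1-o(1)$ over $\Phi$, the two scans agree after $t_*$ sweeps with probability $1-o(1)$, uniformly in $\eta$ and in the initial solutions.
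\end{proposition}

\begin{proof}
Fix $\Phi$ as in Lemmas \ref{lem:formula} and \ref{lem:annealed}. Suppose that $\mathcal A$ holds and that the scans disagree at the end. There is $t_0\in(s,t_*/2]$ with $g_{t_0}\le S(t_0,t_*)$. Otherwise $S(\cdot,t_*)$ would double $t_*/2-s$ times and exceed $nt_*$. Put $\ell=S(t_0,t_*)$, so that $\ell\ge t_*/2$ by Lemma \ref{lem:alive}. Let $W$ be a skeleton of $(t_0,t_*]$ and put $N=|W|$. Then $N\ge\ell/6\ge8L$.

We first count the possible skeletons. Join two pairs (good clause, sweep) if the clauses share a good variable and the sweeps differ by at most $3$. This graph has maximal degree at most $7kD$. The nodes in $(t_0,t_*]$ are connected to the root through parents and children in this interval. Each of them is within one sweep of a node of $W$ with the same clause. So the $N$ distinct pairs given by $W$ form a connected set. Including the choice of the blocked variable in each clause, there are at most $mt_*(7ek^2D)^N$ possibilities.

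Next we count the sites in the windows of $W$. The windows meeting a given sweep $t$ belong to nodes in sweeps $t$ and $t+1$. These nodes have distinct clauses, and by Corollary \ref{cor:thin} there are at most $2M\le2^{-k/5}n$ of them. By (R1), their windows have at most $7$ repeats per node in sweep $t$. Each node is counted for at most two sweeps, so there are at most $14N$ repeats in total. After also discarding bad sites, the windows contain at least $(k-28)N$ distinct good sites.

The blocked sites among them are nodes in sweeps $t\ge t_0$. So there are at most $\ell+g_{t_0}\le12N$ of them, and they can be chosen in at most $k^{12N}$ ways. At each of the remaining good sites, the proposal is prescribed, since it falsifies a given literal. This has probability at most $2^{-(k-40)N}$.

A union bound over the skeletons whose windows contain at least $(k-28)N$ good sites now bounds the probability of disagreement by
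$$
\PP_\xi(\mathcal A^c)+mt_*\sum_{N\ge8L}\big(7e\,2^{40}k^{14}D2^{-k}\big)^N\le o(1)+2mt_*n^{-8}=o(1).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pinned}]
Let $P_x$ be the heat-bath update at a good variable $x$, which is an orthogonal projection in $L^2(\mu^\eta)$. Let $Q$ be the operator of $t_*$ sweeps and let $\Pi f=\mu^\eta(f)$. By Proposition \ref{prop:couple}, $Q-\Pi$ has norm at most $1/8$ on $L^\infty$. It has norm at most $2$ on $L^1(\mu^\eta)$, hence at most $1/2$ on $L^2(\mu^\eta)$ by the Riesz--Thorin theorem. For $f$ of mean zero, telescoping the product $Q$ gives
$$
\tfrac12\|f\|_2\le\|f-Qf\|_2\le t_*\sum_{x\notin B}\|f-P_xf\|_2 .
$$
Square, apply Cauchy--Schwarz, and use $\|f-P_xf\|_2^2=\mu^\eta(\Var_xf)$.
\end{proof}

\section{Estimates for the random formula}\label{sec:formula}

\begin{proof}[Proof of Lemma \ref{lem:formula}]
(R1) Expose the $kj$ variables of $j$ given clauses one at a time. Each repeats an earlier one with conditional probability at most $2kj/n$. For $j\le2^{-k/5}n$, the probability that some $j$ clauses have at least $7j$ repeats is at most
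$$
\binom mj\binom{kj}{7j}\Big(\frac{2kj}n\Big)^{7j}\le\Big[2^k(2k^2)^7\Big(\frac jn\Big)^6\Big]^j\le\Big(\frac jn\Big)^{j/2}.
$$
The sum over $j$ is $o(1)$.

(R2) By Cayley's formula, the expected number of connected sets of $j$ clauses is at most
\begin{equation}\label{eq:connected}
\binom mj j^{j-2}(k^2/n)^{j-1}\le nD^j/j^2 .
\end{equation}
Apply Markov's inequality and sum over $j$.

(R3) For a fixed set $U$, a random clause $c$ satisfies $\E\,2^{|\vbl(c)\cap U|}\le(1+|U|/n)^k$. So the contribution $J$ of any fixed family of clauses to $\deg(U)$ satisfies $\E\,2^J\le e^{\alpha k|U|}\le2^{D|U|/2}$. Hence
$$
\PP(J>D|U|/2+u)\le2^{-u}.
$$
Taking $u=2n$ and a union bound over $U$ proves the first claim. For the second, condition on a connected set $T$ of $j$ clauses. They contribute at most $kj$ to $\deg(U)$, and there are at most $2^{kj}$ sets $U\subset\vbl(T)$. Take $u=9kj+3L$ for the other clauses. By \eqref{eq:connected}, the failure probability is at most $\sum_jnD^j2^{-8kj}n^{-3}=o(1)$.

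(R4) Let $|F|=j$ with $1\le j\le\gamma n$. A clause has at least $k/100$ variables in $F$ with probability at most $2^k(j/n)^{k/100}\le2^{-3k}(j/n)^{k/500}$. Put $u=\lceil j/100+2^{-k}n\rceil$. The probability that $u$ clauses have this property is at most
$$
\Big(\frac{em}u\,2^{-3k}(j/n)^{k/500}\Big)^u\le e^{-u}(j/n)^{2j}.
$$
There are at most $(n/j)^{2j}$ sets $F$, so the failure probability is at most $n\exp(-2^{-k}n)$.

(R5) Fix $\sigma,\sigma'$. Given the variables of a clause, at most $k$ sign patterns make it critical. So the number of critical clauses is dominated by a binomial variable of mean at most $nk^{-39}$. It exceeds $n/\log_2k$ with probability at most $(ek^{-39}\log_2k)^{n/\log_2k}\le2^{-30n}$. Take a union bound over the $4^n$ pairs.
\end{proof}

\end{document}
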